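\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bL}{\overline{\Lambda}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
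\DeclareMathOperator*{\colim}{colim}

\title{Invariance of the tame Betti automorphic category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Betti geometric Langlands predicts that the category of nilpotent sheaves on $Bun_G$ is insensitive to the complex structure of the curve. Nadler and Shende proved this for microsheaves on the stable Higgs locus, when that locus is a Weinstein manifold. F{\ae}rgeman and Kj{\ae}rsgaard recently proved it for the whole category, without ramification and with coefficients of characteristic zero.

We prove it for the whole category for every reductive group, allowing parahoric level structures or monodromic twists, and with coefficients in any commutative ring or ring spectrum. The argument is topological. After correcting the scaling flow by a Kempf--Ness gradient flow, the nilpotent cone of the entire stack, unstable points included, behaves like the core of a Liouville manifold.
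\end{abstract}

\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$ and a family $C \to S$ of connected smooth projective curves over a smooth complex variety, with disjoint sections $y_1, \ldots, y_k$, where $k \ge 0$. We write $\fM \to S$ for any of the following stacks:
\begin{enumerate}
\item[(a)] $G$-bundles on the fibers of $C \to S$, with a Borel reduction at each $y_j$;
\item[(b)] a torsor for an algebraic torus $T$ over the stack in (a);
\item[(c)] $G$-bundles with a parahoric level structure of fixed type at each $y_j$.
\end{enumerate}
Case (b) covers reductions to the unipotent radical of a Borel. It also covers the determinant line bundle, whose monodromic sheaves are those of quantum geometric Langlands.

Cotangent vectors to a fiber $\fM_t$ are Higgs fields, and the nilpotent ones form the cone $N_t \subset T^*\fM_t$. In case (b) we mean by this the pullback of the cone of (a). The automorphic category of \cite{BN} is $Sh_{N_t}(\fM_t)$, the category of sheaves microsupported in $N_t$. Our sheaves live in the classical topology, are subject to no finiteness conditions, and take values in modules over an arbitrary commutative ring or commutative ring spectrum.

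To compare different fibers, Nadler and Yun \cite{NY1, NY2} construct in case (a) a closed conic Lagrangian $\cN \subset T^*\fM$ which maps bijectively onto the union of the $N_t$ in the relative cotangent stack. In particular, $\cN$ contains no nonzero covector pulled back from $S$. We define $\cN$ in case (b) by pullback, and in case (c) by pushforward, as explained before Corollary \ref{cor: parahoric}.

Our main result is:

\begin{theorem} \label{thm: main}
Let $S'$ be a contractible manifold with a $C^\infty$ map to $S$. For every $t \in S'$, restriction is an equivalence
$$Sh_{\cN}(\fM \times_S S') \xrightarrow{\ \sim\ } Sh_{N_t}(\fM_t).$$
Thus the automorphic categories form a local system over the moduli of pointed curves.
\end{theorem}
\begin{proof}
In cases (a) and (b) we exhaust $\fM$ by open substacks presented as quotients of spaces of framed bundles. By Proposition \ref{prop: is recurrent}, the nilpotent cone in each such chart is \emph{recurrent}, a dynamical condition stated in Definition \ref{def: recurrent}. Sheaves microsupported in a recurrent cone are deformation invariant by Proposition \ref{prop: invariance}. Corollary \ref{cor: descent} passes from the charts to $\fM$, and Corollary \ref{cor: parahoric} deduces case (c).
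\end{proof}

In particular, the mapping class group of the pointed surface acts on the tamely ramified automorphic categories, already over $\mathbb{Z}$ or the sphere spectrum.

We compare with earlier work. Nadler and Shende \cite{NS2} proved invariance of microsheaves on the stable part of $N_t$, under hypotheses which make the stable Higgs locus a Weinstein manifold. For $Bun_G$ itself with coefficients of characteristic zero, the proof of the geometric Langlands conjecture \cite{GLC} shows that the fibers are abstractly equivalent. The finer statement about restriction was conjectured by Nadler and Yun, and proved by F{\ae}rgeman and Kj{\ae}rsgaard \cite{FK}. They work with no marked points or twisting, in genus at least one, with $[G,G]$ simply connected, and over an algebraically closed coefficient field of characteristic zero. Their proof generates the category by Eisenstein series and Hecke translates of the Whittaker sheaf, using the nonvanishing theorem of \cite{FR}. Theorem \ref{thm: main} removes all of these restrictions. Its proof uses no Hecke operators, and is a direct topological argument of the kind asked for in \cite{NY2}.

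The same method says something about the microlocalization functor considered in \cite{NS2}. Take $\fM_t = Bun_G(C_t)$ and restrict to the semistable Higgs bundles:
\begin{equation} \label{eq: mu}
\mu: Sh_{N_t}(Bun_G(C_t)) \to \mu sh_{N_t}\big((T^*Bun_G(C_t))^{ss}\big).
\end{equation}
The kernel of $\mu$ consists of the sheaves whose microsupport has no semistable point.

\begin{theorem} \label{thm: kernel}
For every $G$ and in every degree, the equivalences of Theorem \ref{thm: main} preserve $\ker \mu$. Hence the quotient $Sh_{N_t}(Bun_G(C_t))/\ker \mu$ is locally constant in $t$.
\end{theorem}

The proof is at the end of Section \ref{sec: stack}. We do not treat wild ramification. Nor do we prove invariance of the sheafified target of \eqref{eq: mu}, so we do not reprove the theorem of \cite{NS2}. Invariance of that target would follow from a positive answer to the next question, which is suggested by the results of \cite{MN} on $D$-modules.

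\begin{question}
Is the functor \eqref{eq: mu} a Verdier quotient?
\end{question}

\begin{remark}
The idea of transporting a sheaf by contracting it onto a core and taking nearby cycles comes from \cite{NS1}. The obstacle on a stack is that scaling sends every nonzero covector in a chart to infinity. A nilpotent Higgs field can be held in a compact set by moving it along the group orbit at the same time. But this motion must not stretch the orbit too quickly, or spurious components appear in the core. Gradient flows of convex functions do not increase distances, and this is why we use the Kempf--Ness function.
\end{remark}

\section{Recollections from geometric invariant theory}

The original references for this section are \cite{Kempf, Kirwan, Ness}; see \cite{GRS} for a detailed account.

Let $\Gamma$ be a connected reductive group with maximal compact subgroup $K$, and give $\mathfrak p = i \mathfrak k$ a rational invariant inner product. Let $\cX$ be a smooth closed $\Gamma$-subvariety of the projective space of a representation on which $K$ acts unitarily. For $q \in \cX$ with lift $\hat q$, the Kempf--Ness function $\gamma \mapsto \log |\gamma \hat q|$ is geodesically convex on $K \backslash \Gamma$. Its gradient is given by the $K$-equivariant moment map
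$$m: \cX \to \mathfrak p, \qquad \langle m(q), a \rangle = \tfrac{d}{ds}\big|_{s=0} \log |e^{sa} \hat q|.$$
Put $\iota(q) = \inf_\gamma |m(\gamma q)|$. For a rational cocharacter $\lambda$, write $q_\lambda = \lim_{s \to 0} \lambda(s) q$, and let $\wt(q, \lambda)$ be the weight of $\lambda$ on the line $q_\lambda$.

\begin{lemma} \cite{Kempf, Kirwan, Ness, GRS} \label{lem: git}
\begin{enumerate}
\item The trajectory of $\dot q = -m(q) \cdot q$ through $q$ converges to a critical point $\omega(q)$ of $|m|^2$. There are finitely many critical values. For each $\eta > 0$ there is $\epsilon > 0$ such that any piece of trajectory along which $|m|^2$ drops by at most $\epsilon$ has length less than $\eta$.
\item The points of $\overline{\Gamma q}$ at which $|m| = \iota(q)$ form the single orbit $K \omega(q)$.
\item One has $\wt(q, \lambda) \le \iota(q) |\lambda|$ for every $\lambda$.
\item There are commuting rational cocharacters $b$ and $b'$ with
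$$|b| = \iota(q), \quad \wt(q, b) = |b|^2, \quad \wt(q_b, b') = \langle b, b' \rangle, \quad (q_b)_{b'} \in \Gamma \omega(q).$$
\end{enumerate}
\end{lemma}

The length estimate in (1) comes from the {\L}ojasiewicz inequality. In (4), $b$ is Kempf's optimal cocharacter, or zero if $q$ is semistable. The point $q_b$ is semistable for the centralizer of $b$ with moment map shifted by $b$, and $b'$ degenerates it to a closed semistable orbit.

\begin{lemma} \label{lem: limits}
Let $\Gamma$ act trivially on a variety $S$, and let $O \subset \cX \times S$ be locally closed and invariant, with $\omega(O) \subset O$. If $Q \subset O$ is compact, then $\omega(Q)$ is relatively compact in $O$.
\end{lemma}
\begin{proof}
Suppose $q_j \to q$ in $Q$ and $\omega(q_j) \to z$. We must show $z \in O$. Put $c = \omega(q)$. Choose $\eta$ so that the closed ball $B$ of radius $2\eta$ about $c$ meets $O$ in a compact set, and take $\epsilon$ from Lemma \ref{lem: git}(1). For large $j$, the trajectory of $q_j$ reaches a point within $\eta$ of $c$ at which $|m|^2 < |m(c)|^2 + \epsilon/2$. It then stays in $B$ as long as $|m|^2 \ge |m(c)|^2 - \epsilon/2$.

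If infinitely many of these trajectories stay in $B$ forever, then $z \in B \cap O$. Otherwise we start again, replacing $Q$ by $B \cap O$ and $q_j$ by the point of its trajectory at level $|m(c)|^2 - \epsilon/2$. Each repetition lowers the critical value $|m(c)|^2$, so the process stops.
\end{proof}

\section{Geometry of framed Higgs bundles} \label{sec: higgs}

Fix a closed embedding $G \subset SL(V)$ with $r = \dim V \ge 2$, and a Hermitian metric on $V$ for which $G$ is stable under taking adjoints. Write $E_V$ for the vector bundle associated to a $G$-bundle $E$. In this section there are no level structures, and Higgs fields take values in $L = \omega_C(\sum y_j)$.

\subsection*{Harder--Narasimhan types}
A Higgs vector bundle has a Harder--Narasimhan filtration by invariant subbundles, whose polygon is upper semicontinuous in families. If it is semistable, the slopes of the underlying vector bundle differ from its own slope by an amount bounded in terms of the rank and $\deg L$ \cite{Nitsure}.

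By the \emph{type} of a $G$-Higgs bundle $(E, \phi)$ we mean the polygon of $(E_V, \phi)$. If the graded pieces $\cV_j$ have ranks $r_j$ and slopes $\mu_j$, we put $\nu = \sum r_j \mu_j^2$. This is a strictly increasing function of the polygon. The next lemma is the Higgs version of a theorem of Ramanan and Ramanathan \cite{RR}.

\begin{lemma} \label{lem: RR}
At each point $x$ of the curve, the Harder--Narasimhan filtration of $(E_V, \phi)$, indexed by slopes, is the weight filtration of a rational cocharacter of $\mathrm{Aut}(E_x) \cong G$.
\end{lemma}
\begin{proof}
A tensor product of semistable Higgs bundles is semistable. For Higgs fields valued in the canonical bundle this is \cite[Cor.~3.8]{Simpson}. We reduce to that case by pulling back to a double cover $f: \widetilde C \to C_t$ with so many branch points that there is a nonzero map $f^*L \to \omega_{\widetilde C}$; semistability is unaffected, by Galois descent of the filtration. So the filtrations of all the associated bundles define an exact tensor filtration of the fiber functor at $x$. Such a filtration is split by a cocharacter \cite[IV.2]{Saavedra}.
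\end{proof}

For a positive integer $d$ with $2d > \deg L$, let $U_d \subset Bun_G(C/S)$ be the open substack where every subbundle of $E_V$ of rank $i$ has degree at most $d\, i(r-i)$. These substacks have finite type and exhaust $Bun_G(C/S)$. They are modeled on the truncations of \cite{DG}.

\begin{lemma} \label{lem: Ud}
For any Higgs field $\phi$, the bundle $E$ lies in $U_d$ if and only if the type of $(E, \phi)$ lies on or below the parabola $d\, i(r-i)$.
\end{lemma}
\begin{proof}
One direction is clear. If $E \notin U_d$, choose the integer $i$ at which the polygon of the vector bundle $E_V$ exceeds the parabola by the most. Comparing with $i \pm 1$ shows that its slope drops by at least $2d$ at $i$. The corresponding subbundle $\cV'$ therefore has $\mathrm{Hom}(\cV', (E_V/\cV') \otimes L) = 0$, and so is $\phi$-invariant.
\end{proof}

Let $T_G \subset G$ be a maximal torus.

\begin{lemma} \label{lem: torus}
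Given $d$, there is a finite set of components of $Bun_{T_G}(C/S)$ such that every nilpotent $(E, \phi)$ with $E \in U_d$ degenerates isotrivially to some $(E_0, 0)$ with $E_0$ induced from one of these components.
\end{lemma}
\begin{proof}
As in \cite{Ginzburg}, there is a Borel reduction of $E$ whose nilradical contains $\phi$: choose it at the generic point and extend by properness. The pairs admitting such a reduction of a given degree form a constructible set. Countably many of these sets cover the complex points of a stack of finite type, so finitely many do. Conjugating by a regular dominant cocharacter contracts the Borel to $T_G$ and $\phi$ to zero.
\end{proof}

Fix $d$, and choose $d' \ge d$ so that these components map to $U_{d'}$.

\subsection*{A projective embedding}
Let $l$ be large compared with $d'$, and put $n = (r+1) l$. Passing to an \'etale neighborhood in $S$, choose a relative effective divisor $D$ of degree $l$, and sections $x_1, \ldots, x_n$ disjoint from each other, from $D$ and from the $y_j$. Trivialize $L$ along the $x_i$, and put $\theta = \chi(\cO(D))$.

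Let $Y$ parameterize bundles $E \in U_{d'}$ with a frame at each $x_i$. Let $O$ parameterize the same data together with a nilpotent $\phi \in H^0(\mathrm{ad}\, E \otimes L)$. The group $\Gamma = G^n$ changes the frames, and we use the trace form of $V^n$ as inner product. To a point of $O$ we attach
$$\Sigma = H^0(E_V(D)) \subset V^n, \qquad w = (\phi(x_i))_i \in \mathrm{End}(V)^n.$$
This gives a point $(\Sigma, [1 : w])$ of
$$\cX = \mathrm{Gr}(r\theta, V^n) \times \mathbb{P}(\CC \oplus \mathrm{End}(V)^n).$$
Write $O^{SL}$ for the analogue of $O$ for the group $SL(V)$.

\begin{lemma} \label{lem: embedding}
For large $l$, the maps $Y \to \mathrm{Gr}(r\theta, V^n) \times S$ and $O \to \cX \times S$ are locally closed embeddings, and $O$ is closed in $O^{SL}$.
\end{lemma}
\begin{proof}
First let $G = SL(V)$, and add a basis of $\Sigma$ to the data. Since $E_V(D)$ is globally generated, the bundle with this basis is equivalent to its Pl\"ucker map $\pi: \wedge^r \CC^{r\theta} \to H^0(\cO(rD))$. The maps which occur satisfy the Pl\"ucker relations and some open conditions, so form a locally closed set. A frame at $x_i$ is a map $e_i: \CC^{r\theta} \to V$ with $\wedge^r e_i = \pi(x_i)$. As $n > rl$, the linear map $\pi \mapsto (\pi(x_i))_i$ is injective. So the $e_i$ give a locally closed embedding, and we divide by change of basis.

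Next, if $\cV$ varies in a bounded family and $n$ is large, then $H^0(\cV)$ is cut out of $\bigoplus \cV_{x_i}$ by the linear map to $H^1(\cV(-\sum x_i))$. Thus the scheme of sections is a closed subscheme of the scheme of their values. Apply this to Higgs fields and to reductions to $G$. For the latter, realize the affine variety $SL(V)/G$ as a closed orbit in a representation. A reduction compatible with the frames is then a section of the associated bundle which lies in this orbit and has prescribed values at the $x_i$. Finally, it is a closed condition that $\phi$ be nilpotent and lie in $\mathrm{ad}\, E \otimes L$.
\end{proof}

We will compare the instability of a point of $O$ with its type. The argument follows the usual GIT constructions \cite{Nitsure, Simpson2} and their extensions to unstable sheaves \cite{HK, GSZ}. Given subspaces $F_i \subset \cV_{x_i}$, write $H^0(\cV(D); F)$ for the sections with values in them.

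\begin{lemma} \label{lem: sections}
Let $(\cV, \phi)$ be a semistable Higgs vector bundle of rank at most $r$ and slope $\mu_0$, with $|\mu_0| \le r d'$. Let $F_i \subset \cV_{x_i}$ be $\phi(x_i)$-invariant subspaces. For $l$ large, independently of these data,
$$h^0(\cV(D); F) \le \frac{\theta + \mu_0}{n} \sum_i \dim F_i.$$
If equality holds, then $F_i = \cV'_{x_i}$ for an invariant subbundle $\cV'$ which is zero or of slope $\mu_0$, and $H^0(\cV(D); F)$ generates $\cV'(D)$.
\end{lemma}
\begin{proof}
All constants here are independent of $l$. Choose $c$ so that semistable Higgs bundles of rank at most $r$ and slope greater than $c$ have no $H^1$. Let $\cW \subset \cV(D)$ be the invariant subsheaf of sections with values in the $F_i$, and let $\cW'$ be the step of its Harder--Narasimhan filtration with slopes greater than $c$. Then $H^1(\cW') = 0$, and $h^0(\cW/\cW')$ is bounded by a constant.

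Write $\cW' = \cW \cap \cV'(D)$, with $\cV' \subset \cV$ an invariant subbundle of rank $r'$. Consider the nonnegative numbers
$$u_0 = r' \mu_0 - \deg \cV', \quad u_1 = \sum_i \dim \cV'_{x_i}/(F_i \cap \cV'_{x_i}), \quad u_2 = \sum_i \dim F_i/(F_i \cap \cV'_{x_i}).$$
With $\vartheta = (\theta + \mu_0)/n$, Riemann--Roch gives
$$\vartheta \sum_i \dim F_i - h^0(\cW) = u_0 + (1 - \vartheta) u_1 + \vartheta u_2 - h^0(\cW/\cW').$$
Suppose this is at most zero. Since $\vartheta \to 1/(r+1)$ as $l \to \infty$, the numbers $u_0, u_1, u_2$ are bounded by a constant. The bound on $u_0$ bounds the slopes of the vector bundle $\cV/\cV'$ from above. Sections of $\cW/\cW'$ are sections of $(\cV/\cV')(D)$ vanishing at no fewer than $n - u_2$ points, so for large $l$ there are none. Hence $u_0 = u_1 = u_2 = 0$ and $H^0(\cW) = H^0(\cV'(D))$. As $\cV'$ is zero or semistable of slope $\mu_0$, these sections generate $\cV'(D)$.
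\end{proof}

Polarize $\cX$ by $\cO(1, \alpha)$. On $O$ the moment map is
$$m = m_{\mathrm{Gr}}(\Sigma) + \alpha \frac{[w, w^*]}{1 + |w|^2}.$$
A normal nilpotent matrix vanishes, so $|[w, w^*]| \ge c |w|^2$ for nilpotent $w$, with $c > 0$. We fix $\alpha$ so large that $|m| > \sup |m_{\mathrm{Gr}}|$ at all points of $\overline O$ on the hyperplane at infinity.

\begin{proposition} \label{prop: HN}
For $q \in O$ we have $\iota(q)^2 = \nu(q)/n$. The limit $\omega(q)$ lies in $O$ and has the same type as $q$.
\end{proposition}
\begin{proof}
As $w$ is nilpotent, $\overline{\Gamma q}$ contains a point with $w = 0$. So $\iota(q) \le \sup |m_{\mathrm{Gr}}|$, and $\omega(q)$ is not at infinity. With $b, b'$ as in Lemma \ref{lem: git}, it follows that neither $q_b$ nor $(q_b)_{b'}$ is at infinity.

Let $\lambda$ be a cocharacter with $q_\lambda$ not at infinity, and let $F^c \subset V^n$ be the sum of its weight spaces of weight at least $c$. Then $w$ preserves each $F^c$, and only the Grassmannian contributes to the weight. Using that $\lambda$ has trace zero, and then applying Lemma \ref{lem: sections} to the graded pieces $\cV_j$, we find
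\begin{align*}
\wt(q, \lambda) &= \sum_{c \in \mathbb Z} \Big( \dim \Sigma \cap F^c - \frac{\theta}{n} \dim F^c \Big) \le \frac1n \sum_{c} \sum_j \mu_j \dim \gr_j F^c \\
&= \frac1n \sum_{c, j} c\, \mu_j \dim \gr_j (F^c/F^{c+1}) \le |\lambda| \sqrt{\nu/n}.
\end{align*}
The last step is Cauchy--Schwarz. Taking for $\lambda$ a multiple of $b$ gives $\iota^2 \le \nu/n$. On the other hand, the cocharacters of Lemma \ref{lem: RR} at the points $x_i$ together have weight $\sum \mu_j r_j (\theta + \mu_j) = \nu$ and norm $\sqrt{n \nu}$. By Lemma \ref{lem: git}(3), $\iota^2 = \nu/n$.

Equality in Cauchy--Schwarz now shows that $b$ induces the Harder--Narasimhan filtration at each $x_i$, with weights $\mu_j/n$. By the Rees construction, $q_b$ is the Higgs bundle $\bigoplus \cV_j$, framed by means of the splitting $b$. It has the same type as $q$, so lies in $O^{SL}$ by Lemma \ref{lem: Ud}, and hence in the closed subset $O$.

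Now let $F^c$ be the filtration of an integral multiple $\lambda$ of $b'$. Since $\lambda$ commutes with $b$, this is a direct sum of filtrations $F^c_j$ of the spaces $\bigoplus_i (\cV_j)_{x_i}$, and
$$0 = \wt(q_b, \lambda) - \langle b, \lambda \rangle = \sum_{c, j} \Big( h^0(\cV_j(D); F_j^c) - \frac{\theta + \mu_j}{n} \dim F_j^c \Big).$$
So each term is an equality case of Lemma \ref{lem: sections}. The $F_j^c$ therefore come from invariant subbundles of $\cV_j$ of slope $\mu_j$. These are nested, because the spaces of sections generating them are. The associated graded again has the type of $q$, and as before $(q_b)_{b'} \in O$. This point lies in $\Gamma \omega(q)$.
\end{proof}

\subsection*{The corrected scaling flow}
Let $Z$ generate the scaling $\phi \mapsto e^s \phi$. For $\kappa > 0$, consider on $O$ the equation
\begin{equation} \label{eq: flow}
\dot q = Z(q) - \kappa\, m(q) \cdot q.
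\end{equation}
Its solutions are $q(s) = \gamma(s) e^{sZ} q(0)$, where $\dot\gamma \gamma^{-1} = -\kappa\, m(q(s))$. They exist for all time because $m$ is bounded, and they preserve the type.

\begin{proposition} \label{prop: return}
Let $S_0 \subset S$ be compact and let $\kappa$ be large. For each type $\Delta$ occurring over $U_d$, there is a compact set $A_\Delta \subset O$, consisting of points of type at most $\Delta$, which every solution of \eqref{eq: flow} of type $\Delta$ over $S_0$ meets at arbitrarily large times.
\end{proposition}
\begin{proof}
There are finitely many types, so we may fix one. We work over $S_0$, and write $O_\Delta$ for the points of type $\Delta$. They all have the same value of $\iota$.

The components in Lemma \ref{lem: torus} have proper coarse spaces over $S$. So a compact subset of $O$ contains a framed representative of each $(E_0, 0)$, and a compact neighborhood $Q$ of it meets every $\Gamma$-orbit in $O_\Delta$. By Lemma \ref{lem: git}(2), $\omega(O_\Delta) \subset K \omega(Q)$. By Proposition \ref{prop: HN} and Lemma \ref{lem: limits}, the closure of $\omega(O_\Delta)$ is a compact subset of $O$. A point of this closure has type at least $\Delta$ by semicontinuity, and satisfies $\nu/n \le |m|^2 = \nu(\Delta)/n$. So its type is $\Delta$.

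Let $A_\Delta$ be a compact neighborhood of this closure in the open locus of types at most $\Delta$. By Lemma \ref{lem: git}(1), there is $\epsilon > 0$ such that $A_\Delta$ contains every point of $O_\Delta$ with $|m| \le \iota + \epsilon$.

It remains to rule out a solution with $u(s) = |m(q(s))| > \iota + \epsilon$ for all $s \ge 0$. The Kempf--Ness function of $e^{sZ} q(0)$ is
$$\psi_s(\gamma) = \log |\gamma \det \Sigma| + \tfrac{\alpha}{2} \log(1 + e^{2s} |\gamma w|^2),$$
and $0 \le \partial_s \psi_s \le \alpha$. Therefore
$$\psi_0(\gamma(s)) \le \psi_s(\gamma(s)) \le \psi_0(1) + \alpha s - \kappa \int_0^s u^2.$$
The convex function $\psi_0$ has gradient of norm at most $\iota + \epsilon/2$ at some point, and $\gamma(s)$ has moved a distance at most $\kappa \int_0^s u$ in $K \backslash \Gamma$. Hence
$$\psi_0(\gamma(s)) \ge - (\iota + \epsilon/2)\, \kappa \int_0^s u - \mathrm{const}.$$
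Together these give $\kappa \epsilon^2 s/2 \le \alpha s + \mathrm{const}$, which is false for large $s$ once $\kappa > 2\alpha/\epsilon^2$.
\end{proof}

\section{Sheaves on recurrent cones} \label{sec: sheaves}

In this section all manifolds are real. We use the microsupport estimates of \cite{KS}, and the fact that sheaves microsupported in a fixed closed cone are stable under limits and colimits. See \cite{NS1, Kuo} for this theory with general coefficients. We also use quantization of contact isotopies, in the following form.

\begin{lemma} \cite[Thm.~3.7, Rem.~3.9]{GKS}, \cite{Kuo} \label{lem: GKS}
Let $X$ be a manifold and $P$ a contractible manifold. Let $h$ be a smooth family, indexed by $P$, of degree one homogeneous Hamiltonians on $T^*X \setminus X$ with complete flows. Write $\varphi^s$ for its flow on $(T^*X \setminus X) \times T^*P$. Suppose $F \in Sh(X \times P)$, and that $ss(F)$ contains no nonzero covector pulled back from $P$.

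Then there is a sheaf $\cF$ on $X \times P \times \R$ with $\cF|_{s=0} = F$, such that every nonzero covector in $ss(\cF)$ has the form $(\varphi^{-s}(c), (s, h(c)))$ with $c \in ss(F)$. It is functorial in $F$ and compatible with restriction in $P$.
\end{lemma}

Let $M \to S$ be a submersion, and let a Lie group with Lie algebra $\mathfrak a$ act on $M$ preserving the fibers. On $T^*(M/S)$ we have the scaling vector field $Z$, the action vector fields $v_a$ for $a \in \mathfrak a$, and the moment map $J: T^*(M/S) \to \mathfrak a^*$.

Let $\Lambda \subset T^*M$ be closed, conic and invariant, containing no nonzero covector pulled back from $S$. Write $\bL$ for its image in $T^*(M/S)$, and $\Lambda_t$ for the fibers of $\bL$. The map $\Lambda \to \bL$ is proper.

\begin{definition} \label{def: recurrent}
The cone $\Lambda$ is \emph{recurrent} if there are a smooth vector-valued function $H$ on $T^*(M/S)$ and a bounded smooth map $\beta: T^*(M/S) \to \mathfrak a$ such that:
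\begin{enumerate}
\item $\bL = \{J = 0, H = 0\}$. The components of $H$ are fiberwise homogeneous polynomials of positive degree, and locally $|v_a H| = O(|J|)$ for each $a$.
\item For some inner product on $\mathfrak a$, we have $\langle v_a \beta - [a, \beta], a \rangle \le \frac14 |a|^2$ along $\bL$, for all $a$.
\item There is a subset $A \subset \bL$, proper over $S$, which every trajectory of $Z + v_\beta$ on $\bL$ meets at arbitrarily large times.
\end{enumerate}
\end{definition}

The flow in (3) is complete because $\beta$ is bounded. The definition is stable under base change along any $C^\infty$ map to $S$.

\begin{proposition} \label{prop: invariance}
If $\Lambda$ is recurrent, then the sheaf of categories $S' \mapsto Sh_\Lambda(M|_{S'})$ on $S$ is locally constant, and restriction identifies its stalk at $t$ with $Sh_{\Lambda_t}(M_t)$.
\end{proposition}

The proof takes three lemmas. The assertion is local, so we work over a compact neighborhood $S_0$ of a given point of $S$.

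Let $W$ be any compact neighborhood of $A$ in $T^*(M/S)|_{S_0}$. Each point of $W \cap \bL$ flows into the interior of $W$ at some time $s \ge 1$, and by compactness these times can be taken bounded. It follows that the forward orbit of $W \cap \bL$ is compact. In particular, the forward orbit $M'$ of the part of the zero section interior to $W$ is a relatively compact open subset of $M|_{S_0}$. Every trajectory in the zero section enters $M'$ and stays there.

\begin{lemma} \label{lem: compact}
Over any open subset or point of the interior of $S_0$, the restriction $Sh_\Lambda(M) \to Sh_\Lambda(M')$ is an equivalence.
\end{lemma}
\begin{proof}
The flow on $M$ has the form $x \mapsto \gamma(x, s) x$, with $\gamma$ valued in the group. Let $\widetilde M \subset M \times \R$ be the open set where $\gamma(x,s) x \in M'$. The maps $p_1(x,s) = x$ and $p_2(x,s) = \gamma(x,s) x$ are submersions onto $M$ and $M'$ whose fibers are intervals. Since $\Lambda$ is invariant and annihilates the tangent spaces to the orbits, $p_1^* \Lambda = p_2^* \Lambda$. By \cite[Prop.~2.7.8, 5.4.5]{KS}, pullback identifies both categories with sheaves on $\widetilde M$ microsupported in this cone. Setting $s = 0$ shows that the resulting equivalence is restriction.
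\end{proof}

Keep $M'$ fixed, and enlarge $W$ to a compact neighborhood of $A \cup \overline{M'}$. We write $X_g$ for the fiberwise Hamiltonian vector field of $g$, with the sign for which $X_{\langle J, a \rangle} = v_a$.

\begin{lemma} \label{lem: hamiltonian}
There are a compactly supported function $g = \langle J, \chi \beta \rangle$, a smooth function $\rho \ge 0$ with zero set $\bL$, a compact set $W^+ \supset W$ and a number $\delta > 0$ such that, over $S_0$, the flow $\Phi^s$ of the Liouville vector field $Z + X_g$ satisfies:
\begin{enumerate}
\item $\dot\rho \ge \rho/2$ wherever $\rho \le \delta$;
\item a trajectory starting in $W$ stays in $W^+$ as long as $\rho \le \delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W^+$ be a compact neighborhood of the union of $W$ and the forward orbit of $W \cap \bL$. We need a cutoff $\chi$ which varies slowly along the orbits of the group. Take a compact symmetric neighborhood $B$ of the identity, and exhaust $T^*(M/S)$ by compact sets $K_j$ with $B K_j$ in the interior of $K_{j+1}$. A smooth function with values in $[j, j+1]$ on $K_{j+1} \setminus K_j$ changes by a bounded amount under elements of $B$. Averaging its translates against a smooth probability density on $B$ gives a proper function $f$ with $|v_a f| \le \mathrm{const} \cdot |a|$. So a slowly decreasing function of $f$ gives a compactly supported $\chi$, with values in $[0,1]$ and equal to $1$ on $W^+$, such that $|v_a \chi|\, |\beta| \le |a|/8$.

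By Definition \ref{def: recurrent}(2), on a neighborhood of $\bL$ we then have
$$\langle v_a (\chi\beta) - [a, \chi\beta], a \rangle \le \tfrac12 |a|^2.$$
Equivariance of $J$ gives
$$X_g \langle J, a \rangle = -v_a g = -\langle J, v_a(\chi \beta) - [a, \chi\beta] \rangle.$$
Taking $a$ dual to $J$, we find $\frac{d}{ds} |J|^2 \ge |J|^2$ on this neighborhood. The same holds off the support of $\chi$. Next, $X_g = v_{\chi\beta} + O(|J|)$, so Definition \ref{def: recurrent}(1) gives $|X_g H| \le c |J|$ for some $c > 0$. Hence
$$\tfrac{d}{ds} |H|^2 \ge 2 |H|^2 - 2c |H| |J| \ge |H|^2 - c^2 |J|^2.$$
So $\rho = |H|^2 + 2c^2 |J|^2$ satisfies (1) for small $\delta$.

On $W^+ \cap \bL$ the vector field $Z + X_g$ equals $Z + v_\beta$. By compactness, for small $\delta$ every point of $W$ with $\rho \le \delta$ returns to $W$ at some time $s \ge 1$ without leaving $W^+$. Iterating gives (2).
\end{proof}

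Over a small coordinate ball $S_1$ about our given point, we can trivialize the part of the family that matters. That is, there is an open embedding $M_1 \times S_1 \subset M$ over $S_1$, and a set
$$\cB = \{(x, \xi) \in T^*M_1 : x \in M_2,\ |\xi| \le R\}, \qquad M_2 \subset M_1 \text{ compact},$$
such that over $S_1$ both $W^+$ and the support of $g$ lie in the interior of $\cB \times S_1$. Shrinking $S_1$, we arrange that
\begin{equation} \label{eq: close}
\rho_t < \delta \text{ on } \Lambda_{t'} \cap \cB \qquad \text{for all } t, t' \in S_1.
\end{equation}
For a smooth map $\sigma: P \to S_1$, write $\Lambda_\sigma \subset T^*(M_1 \times P)$ and $M'_\sigma \subset M_1 \times P$ for the pullbacks of $\Lambda$ and $M'$.

\begin{lemma} \label{lem: transport}
Let $P$ be a contractible manifold and $\sigma, \sigma': P \to S_1$ smooth maps. There is a functor
$$\Psi: Sh_{\Lambda_{\sigma'}}(M_1 \times P) \to Sh_{\Lambda_\sigma}(M'_\sigma)$$
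which commutes with restriction to contractible closed submanifolds of $P$, and is the restriction to $M'_\sigma$ when $\sigma = \sigma'$.
\end{lemma}
\begin{proof}
Following Tamarkin \cite{Tamarkin}, we add a variable $z \in \R$. Use coordinates $(x, p, z; \xi, \tau, \zeta)$ on $T^*(M_1 \times P \times \R)$, and put
$$h = z \zeta + \zeta\, g_{\sigma(p)}(x, \xi/\zeta),$$
where the second term is zero for $\zeta \le 0$. This is smooth where $(\xi, \zeta) \ne 0$, and its flow is complete. For $\zeta \le 0$ the flow changes only $z$ and $\zeta$. For $\zeta > 0$, normalize $\zeta = 1$. Then $q = (x, \xi)$ moves by $\Phi^s$ in the fiber over $\sigma(p)$, while
$$\dot\tau = \tau - \partial_p g, \qquad \tfrac{d}{ds}(z + g) = z + g.$$
In particular,
\begin{equation} \label{eq: tau}
\tau(0) = e^{-s} \tau(s) + \int_0^s e^{-s'} (\partial_p g)(\Phi^{s'} q)\, ds'.
\end{equation}

Let $i$ be the inclusion of $\{z = 0\}$. Given $F$, apply Lemma \ref{lem: GKS} to $i_* F$ to obtain $\cF$, and take nearby cycles at $s = \infty$:
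$$\Pi F = \colim_{s_0 \to \infty}\ \lim_{s_1 \to \infty}\ \mathrm{pr}_* (\cF|_{s_0 \le s \le s_1}) \in Sh(M_1 \times P \times \R).$$
Every nonzero covector in $ss(\Pi F)$ is a limit of covectors whose images at times $s_j \to \infty$ lie in $ss(i_* F)$. If $\sigma = \sigma'$, then $h$ vanishes on $ss(i_* F)$. In that case $\cF$ is constant in $s$, and $\Pi F = i_* F$.

\smallskip
\emph{Step 1: $\Pi$ commutes with restriction in $P$.} On $\Lambda_{\sigma'}$ we have locally $|\tau| \le \mathrm{const} \cdot |\xi|$. Along the flow, $x$ is fixed unless it lies in $M_2$, and $|\xi(s)| \le e^s \max(|\xi(0)|, R)$. So by \eqref{eq: tau}, all the sheaves in the definition of $\Pi F$ are microsupported in a single closed cone, on which locally $|\tau| \le \mathrm{const} \cdot (|\xi| + |\zeta|)$. Submanifolds of $P$ are noncharacteristic for this cone. Hence on such sheaves, restriction agrees up to shift with $!$-restriction \cite[Prop.~5.4.13]{KS}, and commutes with limits as well as colimits.

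\smallskip
\emph{Step 2: a point of $ss(\Pi F)$ with $\zeta = 1$ and $(q, \sigma(p))$ interior to $W$ has $z = 0$ and $(q, p, \tau) \in \Lambda_\sigma$.} Write it as a limit of points $(q_j, p_j, \tau_j, z_j)$ whose images at times $s_j \to \infty$ lie in $\Lambda_{\sigma'} \times \{z = 0\}$.

Follow $q_j$ up to time $s_j$. If its trajectory leaves $\cB$, it continues along a ray. As $\Lambda_{\sigma'(p_j)}$ is conic, the last point of the trajectory in $\cB$ lies on it in any case, and so has $\rho < \delta$ by \eqref{eq: close}. By Lemma \ref{lem: hamiltonian}, the trajectory up to that point has $\rho < \delta$ and lies in $W^+$. So it never leaves $\cB$, and $\rho(q_j) \le \delta e^{-s_j/2}$. We conclude that $q \in \Lambda_{\sigma(p)}$.

At time $s_j$ both $\tau$ and $z + g$ are bounded independently of $j$. Passing to the limit gives $z = -g(q) = 0$ and
$$\tau = \int_0^\infty e^{-s} (\partial_p g)(\Phi^s q)\, ds.$$
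Now consider any point of $\Lambda_\sigma$ over $(q, p)$. Where $J = 0$, the Hamiltonian vector field of $g$ on $T^*(M_1 \times P)$ is the infinitesimal action of $\chi\beta$. So the trajectory of this point stays in $\Lambda_\sigma$. It lies over $W^+$, and is therefore bounded. By \eqref{eq: tau}, the $\tau$-coordinate of the point is given by the same integral. This proves the claim.

\smallskip
\emph{Step 3: removing $z$.} For a sheaf $\mathcal G$ on $M_1 \times P \times \R$, let $\mathsf v(\mathcal G)$ be the restriction of $\Gamma_{\{z \ge 0\}} \mathcal G$ to $M'_\sigma \times \{0\}$. Put $\Psi F = \mathsf v(\Pi F)$. Since $\mathsf v(i_* F) = F|_{M'_\sigma}$, this is restriction when $\sigma = \sigma'$.

Choose $\epsilon > 0$ so that covectors over $M'$ with $|\xi| < \epsilon$ are interior to $W$. Let $\mathcal R$ be the region over $M'_\sigma$ where $|\xi| < \epsilon \zeta$, with $\tau$ and $z$ arbitrary. The functor $\mathsf v$ kills sheaves whose microsupport misses $\mathcal R$. With $j_\pm$ the inclusions of $\{\pm z > 0\}$, the cones of the two maps
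$$\Pi F \longleftarrow \Gamma_{\{z \ge 0\}} \Pi F \longrightarrow i_* \Psi F$$
are, up to shift, $j_{-*} j_-^* \Pi F$ and $j_{+!} j_+^* \Pi F$. By \cite[Thm.~6.3.1]{KS}, their microsupports consist of limits of covectors $c - e\, dz$, where $e \ge 0$ and $c \in ss(\Pi F)$ has $z \ne 0$. If $c - e\, dz$ lies in $\mathcal R$, so does $c$, and Step 2 forbids this. So both cones have microsupport disjoint from $\mathcal R$.

By Step 2 again, $ss(\Psi F) \subset \Lambda_\sigma$ where $|\xi| < \epsilon$, and hence everywhere by conicity. The microsupports of the two cones still miss $\mathcal R$ after restriction to a submanifold of $P$, by \cite[Cor.~6.4.4]{KS}. Applying $\mathsf v$ to the restricted diagram and using Step 1, we see that $\Psi$ commutes with restriction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: invariance}]
It suffices to show, for every convex open $S' \subset S_1$ and every $t_0 \in S'$, that restriction $Sh_\Lambda(M|_{S'}) \to Sh_{\Lambda_{t_0}}(M_{t_0})$ is an equivalence. By Lemma \ref{lem: compact}, we may construct and compare objects on $M'$.

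Given $F_0$ on $M_{t_0}$, pull it back to $M_1 \times S'$ and apply Lemma \ref{lem: transport} with $P = S'$, $\sigma(t) = t$ and $\sigma'(t) = t_0$. Call the result $\mathcal E(F_0)$. Since $\sigma$ and $\sigma'$ agree at $t_0$, we have $\mathcal E(F_0)|_{t_0} \cong F_0$, naturally in $F_0$.

Given $F$ on $M|_{S'}$, take $P = S' \times \R$ with
$$\sigma(t, u) = t, \qquad \sigma'(t, u) = t_0 + \vartheta(u)(t - t_0),$$
where $\vartheta: \R \to [0,1]$ is $0$ near $u = 0$ and $1$ near $u = 1$. The cone $\Lambda_\sigma$ has no $du$-component, so $\Psi(\sigma'^* F)$ is constant in $u$. At $u = 0$ it is $\mathcal E(F|_{t_0})$, and at $u = 1$ it is $F$. So $\mathcal E$ is inverse to restriction.
\end{proof}

The proof also keeps track of microsupports.

\begin{corollary} \label{cor: support}
Let $\Lambda$ be recurrent. Let $\Omega \subset \bL$ be open, conic and invariant, and suppose that Definition \ref{def: recurrent}(3) also holds for $\Omega$, with a set $A_\Omega \subset \Omega$. For equivariant $F \in Sh_\Lambda(M)$, the condition $ss(F|_{M_t}) \cap \Omega = \emptyset$ is locally constant in $t$.
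\end{corollary}
\begin{proof}
Choose a compact neighborhood $W_\Omega$ of $A_\Omega$ disjoint from $\bL \setminus \Omega$, and take $W$ to contain it. For small $\delta$, Lemma \ref{lem: hamiltonian}(2) holds also for $W_\Omega$ and some compact $W_\Omega^+$ disjoint from $\bL \setminus \Omega$, by the same proof. Shrink $S_1$ so that each fiber of $W_\Omega^+$ misses $\Lambda_{t'} \setminus \Omega$ for every $t' \in S_1$.

Suppose the condition holds at some $t_0 \in S_1$, and consider the sheaf $\Pi(\sigma'^* F)$ of the preceding proof. Near $u = 0$ it has no microsupport over the interior of $W_\Omega$, since the trajectories in Step 2 would have to end in $\Lambda_{t_0} \setminus \Omega$. Over the interior of $W$ its microsupport has no $du$-component, so is invariant under translation in $u$ by involutivity \cite[Prop.~6.5.2, Thm.~6.5.4]{KS}. Near $u = 1$ the sheaf is the pullback of $i_* F$. So $ss(F|_{M_t})$ misses $A_\Omega$ for all $t \in S_1$. Being conic and invariant, it misses $\Omega$.
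\end{proof}

\section{Sheaves on the moduli stack} \label{sec: stack}

Let $\fM$ be as in case (b), which includes (a), and let $\fM_I$ be the underlying stack from (a). Write $T = T_c \times T_{>0}$, with $T_c$ compact and $T_{>0}$ a vector group. Fix $d$, make the choices of Section \ref{sec: higgs}, and let $Y_d \subset Y$ be the part over $U_d$. Put
$$M_I = \fM_I \times_{Bun_G} Y_d, \qquad M = (\fM \times_{Bun_G} Y_d)/T_{>0}.$$
These are manifolds, proper over $Y_d$ and submersive over $S$, and $\Gamma \times T_c$ acts on $M$. Let $\Lambda \subset T^*M$ be the pullback of $\cN \subset T^*\fM_I$.

\begin{proposition} \label{prop: is recurrent}
Locally on $S$, the cone $\Lambda$ is recurrent.
\end{proposition}
\begin{proof}
A point of $T^*(M_I/S)$ includes a Higgs field $\phi \in H^0(\mathrm{ad}\, E \otimes L(\sum x_i))$, and the moment map for $\Gamma$ records its residues at the $x_i$. Let $H$ be the list of coefficients of the characteristic polynomial of $\phi$ on $E_V$, in a local trivialization over $S$ of the vector bundles in which they take values. This function is $\Gamma$-invariant. Extend it to $T^*(M/S)$ by the linear projection given by a connection on $M \to M_I$. The extension is invariant on the subbundle where the moment map of $T_c$ vanishes, so $|v_a H| = O(|J|)$. This gives condition (1).

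Forgetting the level structure defines a proper equivariant map $\bL \to O|_{U_d}$. Let $\beta$ be a bounded smooth extension of the pullback of $-\kappa m$, obtained by a partition of unity. The flow of $Z + v_\beta$ on $\bL$ covers \eqref{eq: flow}. The sets $A_\Delta$ of Proposition \ref{prop: return} lie over $U_d$ by Lemma \ref{lem: Ud}, so the preimage of their union satisfies (3).

For (2), write $a = a_0 + a_1$, with $a_0 \in \mathfrak k \oplus \mathrm{Lie}\, T_c$ and $a_1 \in \mathfrak p$. Along $\bL$, equivariance of $m$ under the compact group gives
$$v_a \beta - [a, \beta] = v_{a_1} \beta - [a_1, \beta].$$
The first term lies in $\mathfrak p$, and $\langle v_{a_1} \beta, a_1 \rangle \le 0$ by convexity of the Kempf--Ness function. The second lies in $\mathfrak k$, and has norm at most $c |a_1|$ because $m$ is bounded. Use the inner product with squared norm $\|a\|^2 = \epsilon^2 |a_0|^2 + |a_1|^2$. Then the left side of (2) is at most $\epsilon^2 c |a_0| |a_1| \le \epsilon c \|a\|^2/2$, and we take $\epsilon$ small.
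\end{proof}

\begin{corollary} \label{cor: descent}
Theorem \ref{thm: main} holds in cases (a) and (b).
\end{corollary}
\begin{proof}
Nilpotent sheaves are locally constant along the contractible orbits of $T_{>0}$. So by descent,
$$Sh_\cN(\fM|_{U_d}) = \lim_{[p]} Sh_{\Lambda \times 0}(M \times \Gamma^p),$$
and likewise after any base change in $S$. The $p$-th term is the category of local systems on $\Gamma^p$ with values in $Sh_\Lambda(M)$. Over small contractible open subsets of $S'$, Propositions \ref{prop: is recurrent} and \ref{prop: invariance} show that restriction to any fiber is an equivalence on each term, hence on the limit. So the categories attached to $\fM|_{U_d}$ form a locally constant sheaf on $S'$ with the expected stalks. As $S'$ is contractible, the theorem holds for $\fM|_{U_d}$. Now take the limit over $d$.
\end{proof}

The same descent along $T$ gives the result for sheaves with any prescribed monodromy.

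In case (c), there is a smooth projective map $p: \fM_I \to \fM$ whose fibers are flag varieties. We define $\cN \subset T^*\fM$ as the set of covectors whose pullback to some point of the fiber lies in the cone of $\fM_I$. The pullback to every point of the fiber then lies there too. Indeed, given a covector $\xi$ whose Higgs field is nilpotent, each point $x$ of the fiber determines a unique $\tau(x) \in T^*_t S$ such that $p^*\xi + \tau(x)$ lies in the cone of $\fM_I$. The graph of $\tau$ is algebraic, compact and connected, so $\tau$ is constant.

\begin{corollary} \label{cor: parahoric}
Theorem \ref{thm: main} holds in case (c).
\end{corollary}
\begin{proof}
By what we just said, both $p^*$ and its right adjoint $p_*$ preserve nilpotent sheaves. The functor $p^*$ is conservative and preserves limits, so is comonadic. This holds over $S'$ and over $t$. By proper base change, restriction to $t$ commutes with $p^*$ and $p_*$. So the equivalence of case (a) identifies the two comonads, and hence their categories of comodules.
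\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: kernel}]
A $G$-Higgs bundle is semistable exactly when its adjoint Higgs bundle is, that is, when the cocharacter of Lemma \ref{lem: RR} is central. The central part of this cocharacter is determined by the component of $Bun_G$, and its squared norm is $\nu$. So on a given component, the semistable Higgs bundles have a single type $\Delta$, and all others have larger $\nu$. Proposition \ref{prop: return} therefore shows that the semistable part $\Omega \subset \bL$ satisfies the hypothesis of Corollary \ref{cor: support}. Apply that corollary for every $d$.
\end{proof}

\end{document}
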